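# D'Angelo's degree conjecture: a counterexample in dimension two and subquadratic bounds in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Angelo conjectured that a rational proper map $\mathbb B^n\to\mathbb B^N$ has degree at most $2N-3$ if $n=2$, and at most $\frac{N-1}{n-1}$ if $n\ge3$. We disprove the conjecture with an explicit polynomial map $\mathbb B^2\to\mathbb B^9$ of degree $17$. The bound $2N-3$ fails for every $N\ge9$, by an amount growing linearly in $N$. For $n\ge3$ we prove that the degree is at most $\left(\frac{N-1}{n-1}\right)^{n/(n-1)}$, improving the known quadratic bound. We also prove the conjectured sharp bound for $N$ up to an exponential function of $n$.

## 1. Introduction

Let $\mathbb B^n$ be the unit ball of $\mathbb C^n$, $n\ge2$. The degree of a rational map $f=(P_1,\dots,P_N)/Q$, written in lowest terms, is the largest degree of $P_1,\dots,P_N,Q$.

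Forstnerič [8] proved that a proper holomorphic map $\mathbb B^n\to\mathbb B^N$ which is sufficiently smooth up to the boundary is rational, with degree bounded in terms of $n$ and $N$. Finding the sharp bound is a central problem in the subject. It also arises for proper maps of annuli, which always extend to rational ball maps; see Al Helal, Lebl and Nandi [2, §2].

**Conjecture (D'Angelo; see [3]).** A rational proper map $\mathbb B^n\to\mathbb B^N$ of degree $d$ satisfies
$$d\le 2N-3\quad(n=2),\qquad\qquad d\le\frac{N-1}{n-1}\quad(n\ge3).$$

Monomial maps attain both bounds.

### Previous results

- The conjecture holds for monomial maps, by D'Angelo, Kos and Riehl [3] for $n=2$ and by Lebl and Peters [13] for $n\ge3$.
- For $n=2$ it holds when $N=3$, by Faran [6], and when $N=4$, by recent work of Hu, Shi and Yuan [10].
- For $n\ge3$ it holds for maps of geometric rank one, by Huang, Ji and Xu [11]. Work culminating in that of Ji and Yin [12] proves it for $N\le4n-6$, $n\ge7$. Al Helal [1] proved the weaker bound $d\le n+1$ for maps of maximal geometric rank with $N=n(n+1)/2$.
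- The best general bounds are quadratic in $N$. Meylan [15] proved $d\le N(N-1)/2$ for $n=2$. D'Angelo and Lebl [4] proved $d\le \frac{N(N-1)}{2(2n-3)}$ for all $n\ge2$.

### New results

**Theorem A.** *D'Angelo's conjecture is false. There is a polynomial proper map $\mathbb B^2\to\mathbb B^9$ of degree $17$. For every $N\ge9$ there is a polynomial proper map $\mathbb B^2\to\mathbb B^N$ of degree at least*
$$2N-3+\left\lfloor\frac{N-1}{8}\right\rfloor .$$

Thus no bound of the form $2N+o(N)$ holds, even for polynomial maps.

**Theorem B.** *Let $n\ge3$, and let $f:\mathbb B^n\to\mathbb B^N$ be a rational proper map of degree $d$.*

*(a) One has*
$$d\le\left(\frac{N-1}{n-1}\right)^{\frac{n}{n-1}}.$$

*(b) The conjectured bound $d\le\frac{N-1}{n-1}$ holds under any one of the following assumptions:*
$$d\le n,\qquad N\le n(n-1),\qquad N\le e^{(n-4)/6}.$$

For example, every rational proper map $\mathbb B^3\to\mathbb B^6$ has degree at most $2$. Theorem B also applies to all proper holomorphic maps of annuli, with no regularity assumption.

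Section 2 proves Theorem A and is elementary. Sections 3–5 prove Theorem B and are independent of Section 2.

## 2. The counterexample

Use coordinates $(z,w)$ on $\mathbb C^2$, and put $x=|z|^2$, $y=|w|^2$. By the maximum principle, a nonconstant polynomial map $f$ with $\|f\|^2=1$ on the sphere $x+y=1$ is a proper map of balls.

On the sphere, the numbers $1$ and $-y$ are the roots of $T^2-xT-y$. Waring's formula for power sums therefore gives the classical identities
$$1+(-y)^m=\sum_{i=0}^{\lfloor m/2\rfloor}\frac{m}{m-i}\binom{m-i}{i}x^{m-2i}y^i\qquad(x+y=1).\tag{1}$$
For odd $m$, identity (1) gives D'Angelo's monomial map of degree $m$ with $(m+3)/2$ components, which attains the conjectured bound [3]. We need the cases $m=4$ and $m=17$:
$$1+y^4=x^4+4x^2y+2y^2,\tag{2}$$
$$1-y^{17}=\sum_{i=0}^8c_i\,x^{17-2i}y^i,\tag{3}$$
where
$$(c_0,\dots,c_8)=(1,\ 17,\ 119,\ 442,\ 935,\ 1122,\ 714,\ 204,\ 17).$$
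Let $g=(g_0,\dots,g_8)$ with $g_i=\sqrt{c_i}\,z^{17-2i}w^i$. By (3), $\|g\|^2=1-y^{17}$ on the sphere.

By (2), any three components of the form $z^4h,\ 2z^2wh,\ \sqrt2\,w^2h$ can be replaced by the two components $h,\ w^4h$ without changing the norm on the sphere. D'Angelo and Lebl [5] used this substitution with monomial $h$ to produce further maps of degree exactly $2N-3$. We take $h$ to be a trinomial. Then all three components can be produced exactly by a rotation of $g$, and the substitution saves a dimension.

### The map of degree 17

Put $D=157608$ and
$$h=\frac{\sqrt{94129}\;z^{13}+\sqrt{27494610}\;z^7w^3+\sqrt{909636}\;zw^6}{\sqrt D}.$$
The three integers factor as follows, the first factors being $c_0,\dots,c_8$ in order:
$$\begin{aligned}
94129&=1\cdot94129&&=17\cdot5537&&=119\cdot791,\\
27494610&=442\cdot62205&&=935\cdot29406&&=1122\cdot24505,\\
909636&=714\cdot1274&&=204\cdot4459&&=17\cdot53508.
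\end{aligned}$$
Consequently
$$\begin{aligned}
z^4h&=\tfrac{1}{\sqrt D}\left(\sqrt{94129}\,g_0+\sqrt{62205}\,g_3+\sqrt{1274}\,g_6\right),\\
2z^2wh&=\tfrac{2}{\sqrt D}\left(\sqrt{5537}\,g_1+\sqrt{29406}\,g_4+\sqrt{4459}\,g_7\right),\\
\sqrt2\,w^2h&=\tfrac{\sqrt2}{\sqrt D}\left(\sqrt{791}\,g_2+\sqrt{24505}\,g_5+\sqrt{53508}\,g_8\right).
\end{aligned}$$

Write the right sides as $u_0\cdot g$, $u_1\cdot g$, $u_2\cdot g$ with $u_0,u_1,u_2\in\mathbb R^9$. These vectors are orthogonal because their supports are disjoint. They are unit vectors because
$$\begin{aligned}
94129+62205+1274&=157608=D,\\
5537+29406+4459&=39402=D/4,\\
791+24505+53508&=78804=D/2.
\end{aligned}$$

Complete them to an orthonormal basis $u_0,\dots,u_8$ of $\mathbb R^9$, and define
$$\Phi=\left(h,\ w^4h,\ u_3\cdot g,\ \dots,\ u_8\cdot g\right):\mathbb C^2\to\mathbb C^8 .$$
On the sphere, (2) and (3) give
$$\|\Phi\|^2=|h|^2(x^4+4x^2y+2y^2)+\sum_{i=3}^8|u_i\cdot g|^2=\sum_{i=0}^8|u_i\cdot g|^2=1-y^{17}.\tag{4}$$
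Hence $(\Phi,w^{17})$ is a polynomial proper map $\mathbb B^2\to\mathbb B^9$. Its degree is $17$, whereas $2\cdot9-3=15$.

### All target dimensions $N\ge9$

Write $N-1=8m+r$ with $m\ge1$ and $0\le r\le7$. If $r=0$, put $\psi=1$. Otherwise let $\psi$ be the monomial map of degree $2r-1$ given by (1). In both cases $\psi$ has $r+1$ components and has norm $1$ on the sphere. The map
$$f=\left(\Phi,\ w^{17}\Phi,\ \dots,\ w^{17(m-1)}\Phi,\ w^{17m}\psi\right)$$
has $N$ components. By (4), on the sphere,
$$\|f\|^2=(1-y^{17})\sum_{j=0}^{m-1}y^{17j}+y^{17m}=1 .$$
Its degree is at least $17m+2r-1=2N-3+m$. This proves Theorem A. ∎

## 3. Two lemmas on spaces of polynomials

For a complex vector space $X$, let $S^m(X)$ denote the homogeneous polynomials of degree $m$ on $X$. "General" means belonging to a suitable nonempty Zariski open set.

We use the Loomis–Whitney inequality [14]: a nonempty finite set $B\subset\mathbb R^b$ satisfies $|B|^{b-1}\le\prod_{i=1}^b|\pi_iB|$, where $\pi_i$ is the projection along the $i$th coordinate axis.

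**Lemma 1.** *Let $Z$ and $Z'\neq0$ be finite-dimensional spaces of polynomials. Let $S$ be a space of linear forms of dimension $b+1\ge2$. If $SZ\subset Z'$, then*
$$\dim Z\le\left(1-(\dim Z')^{-1/b}\right)\dim Z'.$$

*Proof.* Choose coordinates so that $S$ is spanned by the first $b+1$ variables, with exponent vectors $\epsilon_0,\dots,\epsilon_b$. Fix a monomial order, and let $A$ and $B$ be the sets of leading exponents of nonzero elements of $Z$ and $Z'$. Then $|A|=\dim Z$, $|B|=\dim Z'$, and $A+\epsilon_i\subset B$ for $0\le i\le b$.

Choose a linear map $\varphi$ to $\mathbb R^b$ that is injective on $B$ and sends $\epsilon_i-\epsilon_0$ to the $i$th standard basis vector. A generic linear map followed by a change of basis does this.

Every point of $\varphi(A+\epsilon_0)$ has a successor in $\varphi(B)$ in each coordinate direction. So the last point of $\varphi(B)$ on any line parallel to an axis lies outside $\varphi(A+\epsilon_0)$. Thus $|\pi_i\varphi(B)|\le|B|-|A|$ for all $i$. Loomis–Whitney gives $|B|^{b-1}\le(|B|-|A|)^b$, which is the claim. ∎

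Given a subspace $A\subset S^d(X)$ and a nonzero linear form $\ell$, put
$$A^{[p]}=\{\,h|_{\ker\ell}\ :\ \ell^ph\in A\,\}\qquad(p\ge0).$$
These are the successive quotients of the filtration of $A$ by powers of $\ell$. Hence the elements of $A$ divisible by $\ell^j$ form a space of dimension $\sum_{p\ge j}\dim A^{[p]}$.

The next lemma is the standard device of differentiating with respect to a moving hyperplane; compare [10, §2.2].

**Lemma 2.** *Let $\Omega\subset X^*\setminus\{0\}$ be nonempty and Zariski open, and let $A,B$ be algebraic subbundles of $\Omega\times S^d(X)$. Suppose that every directional derivative of a local holomorphic section of $A$ is a section of $B$. Then, for general $\ell$ and all $p\ge1$,*
$$S^1(\ker\ell)\cdot A(\ell)^{[p]}\subset B(\ell)^{[p-1]} .$$
*In particular, this applies when $A=B$ is a fixed subspace of $S^d(X)$.*

*Proof.* On a nonempty Zariski open set, the spaces $A(\ell)\cap\ell^pS^{d-p}(X)$ have constant dimension and so form subbundles. There, every element of such a space extends to a local holomorphic section $\ell\mapsto\ell^ph_\ell$. Its derivative in a direction $u\in X^*$ is
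$$\ell^{p-1}\left(p\,u\,h_\ell+\ell\,\partial_uh_\ell\right)\in B(\ell).$$
Hence $(uh_\ell)|_{\ker\ell}\in B(\ell)^{[p-1]}$. ∎

## 4. A filtration that computes the degree

Let $f:\mathbb B^n\to\mathbb B^N$ be a rational proper map of degree $d$, with $n\ge2$. Let $k$ be the dimension of the affine span of the image of a general complex line.

Spans of images of linear subspaces have been used to study ball maps by Faran [7], by Gao and Ng [9], and, through the general hyperplane rank, in [2]. We relate $k$ to $d$ by considering all polynomial relations among the components of $f$ on a line.

**Proposition 3.** *There exist an $n$-dimensional vector space $X$, a nonzero subspace $W\subset S^d(X)$ with $\dim W\le N$, a nonempty Zariski open set $\Omega\subset X^*\setminus\{0\}$, and algebraic subbundles $E_1\supset E_2\supset\cdots$ of $\Omega\times W$ with the following properties.*

1. *The ranks $r_j$ of $E_j$ satisfy $r_1=k$ and $\sum_{j\ge1}r_j=d$.*
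2. *Directional derivatives of local holomorphic sections of $E_{j+1}$ are sections of $E_j$.*
3. *Every element of $E_j(\ell)$ is divisible by $\ell^j$.*
4. *For general $\ell$ and a general two-dimensional subspace $\Lambda\subset X$, restriction to $\Lambda$ is injective on $E_1(\ell)$.*

*Proof.*

**Step 1: polarization.** Homogenize $(Q,P_1,\dots,P_N)$ to a map $F:\mathbb C^{n+1}\to\mathbb C^{N+1}$. Its components are forms of degree $d$ without a common factor. On both spaces, let a dot denote the standard bilinear product, put $J=\operatorname{diag}(-1,1,\dots,1)$, and put $\langle a,b\rangle=a\cdot J\bar b$.

Since $f$ is proper, $\langle F(x),F(x)\rangle$ vanishes on the cone $\langle x,x\rangle=0$ and is therefore divisible by $\langle x,x\rangle$. Define the polynomial map $G(\xi)=J\,\overline{F(J\bar\xi)}$. Polarization gives
$$\xi\cdot x=0\quad\Longrightarrow\quad G(\xi)\cdot F(x)=0.\tag{5}$$

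**Step 2: relations on a general line.** The base locus of $F$ in $\mathbb P^n$ has codimension at least two, so a general line $\mathbb P(L)$ misses it. On such a line, $F$ defines a surjection $\mathcal O^{N+1}\to\mathcal O(d)$. Every vector bundle on $\mathbb P^1$ is a sum of line bundles, so the kernel is
$$\bigoplus_{i=1}^N\mathcal O(-a_i),\qquad a_i\ge0,\qquad\sum_ia_i=d.$$

For a basis $(x,v)$ of $L$, put
$$R_j(x,v)=\{s\in\mathbb C[t]^{N+1}:\ \deg s\le j,\ \ s(t)\cdot F(x+tv)\equiv0\}.$$
This is the space of sections of the kernel twisted by $\mathcal O(j)$, so
$$\dim R_j=\sum_i\max(j-a_i+1,0).$$
The dimensions for $0\le j\le d$ are upper semicontinuous in $L$ and determine the $a_i$. Hence the $a_i$ are constant on a nonempty Zariski open subset $\mathcal U$ of the Grassmannian. Over $\mathcal U$, the spaces $R_j(x,v)$ form vector bundles.

Put $K_j(x,v)=\{s(0):s\in R_j(x,v)\}$. The kernel of evaluation at $0$ is $tR_{j-1}$, so
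$$\dim K_j=\#\{i:a_i\le j\}.$$
The spaces $K_j$ increase with $j$ and annihilate $F(x)$. For $j\ge1$ define
$$\widetilde E_j(x,v)=K_{j-1}(x,v)^\perp/\,\mathbb CF(x),$$
where $\perp$ refers to the bilinear product. Its dimension is $r_j=\#\{i:a_i\ge j\}$, so $\sum_jr_j=d$. Also $\widetilde E_1=\operatorname{span}F(L)/\mathbb CF(x)$, so $r_1=k$.

**Step 3: derivatives.** The following computation is a form of the classical Grauert–Mülich argument [16, Chapter II]. Let $s(t;x,v)$ be a local holomorphic section of $R_j$. Differentiate $s\cdot F(x+tv)=0$ in a direction $u$, once in the variable $v$ and once in $x$:
$$(\partial^v_us)\cdot F+t\,s\cdot\partial_uF=0,\qquad(\partial^x_us)\cdot F+s\cdot\partial_uF=0 .$$
Thus $\partial_u^vs-t\,\partial_u^xs\in R_{j+1}$. Evaluating at $t=0$ shows that $v$-derivatives of sections of $K_j$ lie in $K_{j+1}$.

Now let $y$ be a section of $K_j^\perp$ and $\kappa$ a section of $K_{j-1}$. Differentiating $y\cdot\kappa=0$ gives $(\partial^v_uy)\cdot\kappa=0$. So, for fixed $x$, derivatives of sections of $\widetilde E_{j+1}$ lie in $\widetilde E_j$.

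**Step 4: the choice of base point.** Consider the two-dimensional subspaces of $\mathbb C^{n+1}$ on which $\langle\,,\rangle$ is degenerate. They separate the Grassmannian into two nonempty open sets, where the form is definite and indefinite respectively. A proper algebraic subset cannot disconnect the Grassmannian. So $\mathcal U$ is connected and meets both open sets, and it therefore contains a degenerate subspace $L_0$. Fix a nonzero $x\in L_0$ with $\langle x,L_0\rangle=0$. Then $F(x)$ is a nonzero null vector.

Put $X=\{\xi:\xi\cdot x=0\}$, and choose a complement $T$ of $\mathbb Cx$ in $\mathbb C^{n+1}$. Identify $v\in T$ with the linear form $\ell(\xi)=\xi\cdot v$ on $X$; this identifies $T$ with $X^*$. Since $L_0\in\mathcal U$, the span of $x$ and a general $v\in T$ also belongs to $\mathcal U$.

For $y\in\mathbb C^{N+1}$, define $\hat y\in S^d(X)$ by $\hat y(\xi)=G(\xi)\cdot y$. Let $W$ be the space of all $\hat y$. By (5), the map $y\mapsto\hat y$ kills $F(x)$. Hence $\dim W\le N$, and we may define $E_j(\ell)$ as the image of $\widetilde E_j(x,v)$ in $W$.

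**Step 5: injectivity.** Let $\Lambda_0=J\overline{L_0}\subset X$. Suppose that $y\in\operatorname{span}F(L_0)$ and $\hat y|_{\Lambda_0}=0$. Then $\langle y,F(x')\rangle=0$ for all $x'\in L_0$, so $y$ and $F(x)$ span a totally isotropic subspace. In signature $(N,1)$ such a subspace has dimension at most one. Thus $y\in\mathbb CF(x)$.

The map $\widetilde E_1(x,v)\to S^d(\Lambda)$ therefore has full rank $k$ when $\operatorname{span}(x,v)=L_0$ and $\Lambda=\Lambda_0$. In general, for a basis $\xi,\xi'$ of $\Lambda$, its rank is the rank of the coefficient matrix of the polynomial
$$(\tau,t)\mapsto G(\xi+\tau\xi')\cdot F(x+tv).$$
This rank is lower semicontinuous, so the map is injective for general $(v,\Lambda)$. Hence $\widetilde E_j\to E_j$ is an isomorphism for all $j$ over a nonempty Zariski open set $\Omega$. Properties 1, 2 and 4 follow, and $W\neq0$ because $d\geq 1$.

**Step 6: divisibility.** If $\xi\in X$ and $\ell(\xi)=0$, then (5) gives $G(\xi)\cdot F(x+tv)=0$ for all $t$. This proves property 3 for $j=1$.

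Suppose it holds for $j$. A local section of $E_{j+1}\subset E_j$ has the form $\ell^jh_\ell$. By property 2, its derivative
$$j\,u\,\ell^{j-1}h_\ell+\ell^j\partial_uh_\ell$$
is divisible by $\ell^j$. Taking $u$ not proportional to $\ell$ shows that $\ell$ divides $h_\ell$. ∎

## 5. Proof of Theorem B

Keep the notation of Proposition 3.

### 5.1. The degree in terms of $k$

Fix a general $\ell$ and complete it to coordinates $\ell,\omega_1,\dots,\omega_{n-1}$ on $X$. Regard polynomials on $\ker\ell$ as polynomials in $\omega$, and put
$$I_j=\bigoplus_{p\ge1}\ell^p\,E_j(\ell)^{[p]} .$$
Then $\dim I_j=r_j$ and $I_{j+1}\subset I_j$. Let $Z=\ell^{-1}I_{j+1}$. We have $\ell Z\subset I_j$, and Lemma 2 gives $\omega_iZ\subset I_j$ for all $i$. Thus
$$S^1(X)\,Z\subset I_j.$$
In particular,
$$r_2>0\quad\Longrightarrow\quad k=r_1\ge n.\tag{6}$$

Put $\alpha=1/(n-1)$. Whenever $r_j>0$, Lemma 1 with $b=n-1$ gives $r_{j+1}\le r_j-r_j^{1-\alpha}$. Therefore
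$$r_{j+1}^{1+\alpha}\le r_{j+1}\,r_j^{\alpha}\le r_j^{1+\alpha}-r_j .$$
Summing over $j$ yields
$$d=\sum_jr_j\le k^{n/(n-1)}.\tag{7}$$

### 5.2. The target dimension in terms of $k$

For $0\le a\le n-1$, let $\nu_a=\dim W|_\Pi$ for a general subspace $\Pi\subset X$ of dimension $a+1$. Then $\nu_0=1$ and $\nu_{n-1}\le N$.

For $a\ge1$, choose such a $\Pi$, a general $\ell$, and a general two-dimensional subspace $\Lambda\subset\Pi$. Let $U\subset W|_\Pi$ consist of the elements divisible by $\ell|_\Pi$. Then $\dim U=\nu_a-\nu_{a-1}$. Let $U_0\subset U$ be the kernel of restriction to $\Lambda$, and let $\delta_a$ be its dimension for these general choices.

By properties 3 and 4, $U|_\Lambda$ contains the $k$-dimensional space $E_1(\ell)|_\Lambda$. Hence $\nu_a-\nu_{a-1}\ge k+\delta_a$. Summing over $a$ gives
$$N-1\ \ge\ (n-1)k+\sum_{a=1}^{n-1}\delta_a .\tag{8}$$
In particular $k\le\frac{N-1}{n-1}$. Together with (7), this proves part (a).

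If $r_2=0$, then $d=k$ and the conjectured bound holds. If $r_2>0$, then (6) and (8) give both $d\ge n+1$ and $N\ge n(n-1)+1$. This proves part (b) under either of its first two assumptions.

### 5.3. The exponential range

We show that the terms $\delta_a$ in (8) compensate for the difference $d-k$.

**Lemma 4.** *For $3\le a\le n-2$,*
$$\delta_a\ \ge\ \frac{N^{-2/a}}{1-N^{-1/(a-2)}}\,(d-k).$$

*Proof.* Choose a general subspace $\Pi'\subset X$ of dimension $a+2$, and then a general linear form $\ell'$. The subspace $\Pi=\Pi'\cap\ker\ell'$ is general of dimension $a+1$.

Let $Z_p=(W|_{\Pi'})^{[p]}$, taken with respect to $\ell'$. Then $Z_0=W|_\Pi$, and $\dim Z_p\le N$ for all $p$. Lemma 2, applied to the fixed space $W|_{\Pi'}$, gives
$$S^1(\Pi)\,Z_{p+1}\subset Z_p.\tag{9}$$
By Lemma 1, $\dim Z_{p+1}\le\theta\dim Z_p$, where $\theta=1-N^{-1/a}$.

By properties 3 and 4, $E_j(\ell')$ restricts injectively to $\Pi'$, and its elements are divisible by $\ell'^{\,j}$. So $r_j\le\sum_{p\ge j}\dim Z_p$. It follows that
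$$d-k=\sum_{j\ge2}r_j\le\sum_{p\ge2}(p-1)\dim Z_p\le\frac{\dim Z_2}{(1-\theta)^2}=N^{2/a}\dim Z_2.\tag{10}$$

Now choose $\ell$ and $\Lambda\subset\Pi$ as in §5.2. Let $S$ be the space of linear forms on $\Pi$ vanishing on $\Lambda$; it has dimension $a-1$. By (9), $S^2(\Pi)Z_2\subset W|_\Pi$, and hence $S\cdot(\ell Z_2)\subset U_0$. Since $\dim U_0=\delta_a\le N$, Lemma 1 with $b=a-2$ gives
$$\dim Z_2\le\left(1-N^{-1/(a-2)}\right)\delta_a .$$
Combining this with (10) proves the lemma. ∎

Assume that $\lambda=\log N\le(n-4)/6$. Since $N\ge n\ge3$, we have $\lambda>0$ and $n>4$. For $b=a-2$,
$$N^{-2/a}\ge1-\frac{2\lambda}{b},\qquad 0<1-N^{-1/b}\le\frac\lambda b .$$
Lemma 4 therefore gives $\delta_a\ge(b/\lambda-2)(d-k)$. Moreover,
$$\sum_{b=1}^{n-4}\left(\frac b\lambda-2\right)=\frac{(n-4)(n-3)}{2\lambda}-2(n-4)\ \ge\ 3(n-3)-2(n-4)=n-1 .$$
Since $d\ge k$, inequality (8) yields
$$N-1\ge(n-1)k+(n-1)(d-k)=(n-1)d.$$
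This completes the proof of Theorem B. ∎

## 6. Remaining questions

For $n=2$, the bound $2N-3$ holds for $N\le4$ and fails for $N\ge9$. We do not decide the cases $5\le N\le8$. The maximal degree lies between $\frac{17}{8}N-O(1)$ and Meylan's bound $N(N-1)/2$, and we do not know whether it grows linearly.

For $n\ge3$, we do not settle the conjecture outside the ranges of Theorem B. By (8), any counterexample must have $k<d$: the image of a general line must span a space of dimension smaller than the degree.

## References

1. A. Al Helal, *Degree of ball maps with maximum geometric rank*, arXiv:2410.14959.
2. A. Al Helal, J. Lebl, A. K. Nandi, *Proper maps of annuli*, arXiv preprint, 2025.
3. J. P. D'Angelo, Š. Kos, E. Riehl, *A sharp bound for the degree of proper monomial mappings between balls*, J. Geom. Anal. 13 (2003), 581–593.
4. J. P. D'Angelo, J. Lebl, *On the complexity of proper holomorphic mappings between balls*, Complex Var. Elliptic Equ. 54 (2009), 187–204.
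5. J. P. D'Angelo, J. Lebl, *Complexity results for CR mappings between spheres*, Internat. J. Math. 20 (2009); arXiv:0708.3232.
6. J. J. Faran, *Maps from the two-ball to the three-ball*, Invent. Math. 68 (1982), 441–475.
7. J. J. Faran, *The linearity of proper holomorphic maps between balls in the low codimension case*, J. Differential Geom. 24 (1986), 15–17.
8. F. Forstnerič, *Extending proper holomorphic mappings of positive codimension*, Invent. Math. 95 (1989), 31–61.
9. Y. Gao, S.-C. Ng, *A hyperplane restriction theorem for holomorphic mappings and its application for the gap conjecture*, arXiv:2110.07673.
10. T. Hu, M. Shi, P. Yuan, *Sharp degree bound for rational proper maps from $\mathbb B^2$ to $\mathbb B^4$*, arXiv:2609.15698.
11. X. Huang, S. Ji, D. Xu, *A new gap phenomenon for proper holomorphic mappings from $B^n$ into $B^N$*, Math. Res. Lett. 13 (2006); arXiv:math/0605068.
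12. S. Ji, W. Yin, *D'Angelo conjecture in the third gap interval*, arXiv:1904.11661.
13. J. Lebl, H. Peters, *Polynomials constant on a hyperplane and CR maps of spheres*, Illinois J. Math. 56 (2012), 155–175.
14. L. H. Loomis, H. Whitney, *An inequality related to the isoperimetric inequality*, Bull. Amer. Math. Soc. 55 (1949), 961–962.
15. F. Meylan, *Degree of a holomorphic map between unit spheres from $\mathbb C^2$ to $\mathbb C^n$*, Proc. Amer. Math. Soc. 134 (2006), 1023–1030.
16. C. Okonek, M. Schneider, H. Spindler, *Vector Bundles on Complex Projective Spaces*, Birkhäuser, 1980.
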